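\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sym}{\nabla^{\mathrm{sym}}}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sm}{\mathcal S}
\newcommand{\II}{\mathcal I}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}
\let\epsilon\varepsilon

\title{Ricci limit spaces without semiconvex functions}
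\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension $n\ge3$ there are non-collapsed Ricci limit spaces on which every semiconvex function, even a locally defined one, is locally constant. Thus Perelman's DC structure of Alexandrov spaces has no counterpart on $\RCD$ spaces. The examples are Baire generic, and their metric tensors can have any modulus of continuity weaker than the Lipschitz one.

More generally, a convex curvature condition satisfied by positive curvature operators either bounds the sectional curvature from below, or has generic limits without non-constant semiconvex functions. We also prove that the $L^2$ integrability of Hessians under a lower Ricci bound cannot be raised to $L^p$, $p>2$, not even for the negative part of the Hessian of a single non-constant Lipschitz function.
\end{abstract}

\maketitle
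\tableofcontents

\section{Introduction}

The subject of this paper is the existence of semiconvex functions on spaces with Ricci curvature bounded from below. Under a lower bound on the \emph{sectional} curvature such functions are the main analytic tool. Squared distance functions on an Alexandrov space are semiconcave, and gradient flows, Perelman's DC charts and the measure-valued curvature tensor are all built on this fact, see \cite{BGP,Per,Pet,AB,LP}. There are DC charts also on geodesically complete spaces with an upper curvature bound \cite{LN}, and on $\RCD$ spaces with an upper curvature bound \cite{KKK}.
\smallskip

On Ricci limit spaces \cite{CC} and on $\RCD$ spaces \cite{AGS,DPG}, second order calculus rests instead on Bochner's inequality, which produces many Lipschitz functions with Hessian in $L^2$, see \cite{Gig}. Semiconvex functions have a theory in this setting too: they generate Lipschitz gradient flows \cite{Stu}, they are described by lower bounds on the Hessian \cite{Han}, and their Hessian is a measure \cite{BG}. These results take the function as given. To our knowledge, it has remained open whether every $\RCD$ space, or even every non-collapsed Ricci limit space, carries a non-constant semiconvex function on some connected open set. We answer this question in the negative.
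\smallskip

The closest earlier results concern two-sided bounds on the Hessian. De Philippis and N\'u\~nez-Zimbr\'on \cite{DPNZ} proved that gradients of harmonic functions vanish at sharp cone points, and used spaces with a dense set of such points to rule out a priori Calder\'on--Zygmund estimates; see also \cite{HMRV}. Their examples are Alexandrov spaces, so they have plenty of semiconvex functions. Other differences between Ricci limits and Alexandrov spaces are known: angles between geodesics may fail to exist \cite{CN}, and collapsed limits may have no manifold points \cite{HNW}. In the positive direction, bi-Lipschitz charts around regular points of non-collapsed $\RCD$ spaces are constructed in the recent preprint \cite{OAI}. Our examples are smooth manifolds with continuous Riemannian metrics, so that all of their points are regular.
\smallskip

Throughout the paper $M$ is a closed connected smooth manifold of dimension $n\ge3$, and $K\in\RR$. Three definitions are needed for the statements. In the first one we ask for the convexity inequality along one shortest path only, and we do not assume Lipschitz continuity.

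\begin{defn}[Semiconvex function]\label{def:sc}
Let $U$ be an open subset of a geodesic metric space. A continuous function $f:U\to\RR$ is \emph{semiconvex} if every point of $U$ has a neighbourhood $V\subseteq U$ and a constant $\lambda\ge0$ with the following property. Any two points of $V$ are joined by at least one constant speed shortest path $\gamma:[0,1]\to U$ such that
\begin{equation}\label{eq:sc}
f(\gamma_t)\le(1-t)f(\gamma_0)+tf(\gamma_1)+\frac\lambda2\,t(1-t)\,\dist(\gamma_0,\gamma_1)^2\qquad\text{for every }t\in[0,1].
\end{equation}
A function is \emph{DC} if it is locally the difference of two semiconvex functions.
\end{defn}

\begin{defn}[Curvature gauge]\label{def:gauge}
A \emph{curvature gauge} is a real function $\Lambda$ on the space of algebraic curvature tensors of $\RR^n$ which is $O(n)$-invariant, concave, positively $1$-homogeneous, and positive on tensors with positive curvature operator. For a smooth metric $g$, we denote by $\Lambda(g)$ the function obtained by evaluating $\Lambda$ on the curvature tensor of $g$ in an orthonormal frame.
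\end{defn}

The main example is the least eigenvalue of the Ricci tensor. We refer to this gauge as $\Ric$.

We call \emph{non-Lipschitz modulus} a non-decreasing function $\omega:(0,\infty)\to(0,\infty)$ such that $t/\omega(t)\to0$ as $t\searrow0$ and $\omega(t)\le\sqrt t$. For instance, $\omega(t)$ may equal $t\log(1/t)$ for small $t$. We work with the Banach spaces $C^\omega$ and $C^0\cap W^{1,q}$ of symmetric $2$-tensors on $M$, whose norms are recalled in Section \ref{sec:metrics}.

\begin{defn}[Limit metrics]\label{def:limit}
Let $\Sm(\Lambda,K)$ be the set of smooth Riemannian metrics $g$ on $M$ with $\Lambda(g)>K$ everywhere. If $E$ is one of the Banach spaces above, $\MM_E(\Lambda,K)$ is the set of positive definite tensors in the closure of $\Sm(\Lambda,K)$ in $E$. A property holds for \emph{generic} $g\in\MM_E(\Lambda,K)$ if it holds outside a countable union of nowhere dense sets.
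\end{defn}

By Baire's theorem, a generic property holds on a dense subset of $\MM_E(\Lambda,K)$. For every $g\in\MM_E(\Ric,K)$, the space $(M,\dist_g,\mathrm{vol}_g)$ is a non-collapsed limit of smooth $n$-manifolds with Ricci curvature larger than $K$. In particular it is a non-collapsed $\RCD(K,n)$ space. Our first theorem is the following.

\begin{thm}\label{thm:main}
Let $n\ge3$ and let $\omega$ be a non-Lipschitz modulus. For generic $g\in\MM_{C^\omega}(\Ric,K)$, every semiconvex function on a connected open subset of $(M,\dist_g)$ is constant.
\end{thm}

On such a space all DC functions are locally constant, there are no DC charts, and no distance function $\dist_g(z,\cdot)$ is semiconcave on any non-empty open set. Taking $M=S^n$ and $K=n-1$, we find $\RCD(n-1,n)$ spaces with these properties that are $(1+\epsilon)$-bi-Lipschitz to the round sphere, for every $\epsilon>0$.

Neither hypothesis can be removed. Non-collapsed $\RCD(K,2)$ spaces are Alexandrov spaces \cite{LS}. For a Lipschitz Riemannian metric, shortest paths are uniformly $C^{1,1}$ by \cite{LY}, and therefore all smooth functions are semiconvex.
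\smallskip

One may hope that a curvature condition between Ricci and sectional restores the existence of semiconvex functions. The second theorem shows that none does.

\begin{thm}\label{thm:dich}
Let $n\ge3$, let $\Lambda$ be a curvature gauge, and let $\omega$ be a non-Lipschitz modulus.
\begin{enumerate}[label=\roman*)]
\item Assume that every tensor $R$ with $\Lambda(R)\ge0$ has non-negative sectional curvature. Then for every $g\in\MM_{C^\omega}(\Lambda,K)$ the space $(M,\dist_g)$ is an Alexandrov space, and $-\dist_g(z,\cdot)^2$ is semiconvex for every $z\in M$.
\item Assume that some tensor $R$ with $\Lambda(R)\ge0$ has a negative sectional curvature. Then for generic $g\in\MM_{C^\omega}(\Lambda,K)$ every semiconvex function on a connected open subset of $(M,\dist_g)$ is constant.
\end{enumerate}
\end{thm}

Item ii) covers the intermediate Ricci curvatures $\Ric_k$ with $2\le k\le n-1$, the sum of the two least eigenvalues of the curvature operator, and $\min\sec+\tau\,\mathrm{scal}$ for every $\tau>0$; see Remark \ref{rem:examples}.
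\smallskip

The third theorem replaces the constant $\lambda$ by an integrable function, and gradients by arbitrary vector fields, which we identify with $1$-forms. If $g\in C^0\cap W^{1,2}$, its Christoffel symbols are in $L^2$. Hence a locally bounded measurable $1$-form $\alpha$ has a distributional symmetric derivative, given in coordinates by
\begin{equation}\label{eq:sym}
(\sym_g\alpha)_{ij}=\tfrac12(\partial_i\alpha_j+\partial_j\alpha_i)-\Gamma_{ij}^k\alpha_k.
\end{equation}
For a locally Lipschitz function $f$ we set $\Hess_gf=\sym_g\mathrm df$.

\begin{thm}\label{thm:Lp}
Let $n\ge3$ and $q\in[2,\infty)$. For generic $g\in\MM_{C^0\cap W^{1,q}}(\Ric,K)$ the following holds. Let $U\subseteq M$ be open and let $\alpha$ be a locally bounded measurable $1$-form on $U$ such that
\[
\sym_g\alpha\ge-h\,g\qquad\text{for some $p>q$ and some }h\in L^p_{\rm loc}(U).
\]
Then $\alpha=0$ almost everywhere. In particular, a locally Lipschitz function $f$ with $\Hess_gf\ge-h\,g$ for such an $h$ is locally constant.
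\end{thm}

The range of $p$ is sharp, because every smooth function has $\Hess_gf\in L^q$. The case $q=2$ says that the exponent provided by Bochner's inequality cannot be improved, even from one side. Remark \ref{rem:smooth} restates this for smooth manifolds. Our theorems concern real-valued functions, and they do not decide whether a Ricci limit space must have small convex neighbourhoods.
\smallskip

Let us describe the proof. Near a small round sphere $\Sigma$ of codimension at least two, we shrink the directions tangent to $\Sigma$ by a factor close to $1-\eta r^\beta$. Here $r$ is the distance from $\Sigma$, $\eta$ is small, and $\beta\in(0,1)$. This creates negative sectional curvature of order $\eta r^{\beta-2}$, which we compensate by shrinking the normal directions as well. The same kind of compensation is behind the warped products of Nabonnand \cite{Nab} and Pan--Wei \cite{PW}. The spheres parallel to $\Sigma$ now have a very large mean curvature vector pointing away from $\Sigma$. Integrating the Hessian over them shows that, on average, a semiconvex function cannot increase when leaving $\Sigma$. By convexity it cannot increase on the way to $\Sigma$ either. A fine net of such spheres then forces the average gradient to be small. This is Proposition \ref{prop:key}, and the theorems follow from it by a blow-up and a Baire category argument. The proofs are in Section \ref{sec:main}, and Section \ref{sec:prel} collects the elementary facts that they use.

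\section{Preliminaries}\label{sec:prel}

We write $B_r$ for the open ball of radius $r$ centred at the origin of $\RR^n$, and $I$ for the identity matrix. The symbol $|\cdot|$ denotes the Euclidean norm of vectors and the operator norm of matrices.

\subsection{Curvature tensors}
Our sign convention is that $R_{ijij}$ is a sectional curvature. For symmetric matrices $A,T$ set
\[
(A\wedge T)_{ijkl}=A_{ik}T_{jl}+A_{jl}T_{ik}-A_{il}T_{jk}-A_{jk}T_{il}.
\]
This is an algebraic curvature tensor, and its Ricci tensor is
\begin{equation}\label{eq:ricKN}
(\tr A)\,T+(\tr T)\,A-AT-TA.
\end{equation}
In coordinates, the curvature tensor of a smooth metric $g$ is
\begin{equation}\label{eq:Rm}
\Rm(g)_{ijkl}=-\tfrac12\big(\partial_i\partial_kg_{jl}+\partial_j\partial_lg_{ik}-\partial_i\partial_lg_{jk}-\partial_j\partial_kg_{il}\big)+\mathcal Q_{ijkl}(g^{-1},\partial g,\partial g),
\end{equation}
where $\mathcal Q$ is a universal trilinear expression.

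A curvature gauge $\Lambda$ is Lipschitz and superadditive, being concave and positively $1$-homogeneous on a finite-dimensional space. By continuity it is non-negative on tensors with non-negative curvature operator.

We denote by $[t_0,t_1,t_2]$ the algebraic curvature tensor whose curvature operator is diagonal in the basis $e_i\wedge e_j$, $i<j$, with eigenvalue $t_0$ if $(i,j)=(1,2)$, $t_1$ if $i\le2<j$, and $t_2$ if $i\ge3$. For $n=3$ the entry $t_2$ plays no role. If $\Pi$ is the orthogonal projection onto the span of $e_3,\dots,e_n$, then
\begin{equation}\label{eq:Pi}
\Pi\wedge I=[0,1,2].
\end{equation}

\begin{rem}\label{rem:examples}
Let $\Ric_k(R)$ be the minimum of $\sum_{i=1}^kR(v_0,v_i,v_0,v_i)$ over orthonormal vectors $v_0,\dots,v_k$, so that $\Ric_{n-1}=\Ric$. This is a curvature gauge. So are the sum of the two least eigenvalues of the curvature operator, and $\min\sec+\tau\,\mathrm{scal}$ for $\tau>0$. Indeed, each is the minimum of an invariant compact family of linear functions that are positive on positive curvature operators. If $k\ge2$ and $t$ is large, all these gauges are non-negative on $[-1,t,t]$. Hence they fall under item ii) of Theorem \ref{thm:dich}.\fr
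\end{rem}

\subsection{Continuous Riemannian metrics}\label{sec:metrics}
We fix a finite atlas of $M$ made of coordinate balls, each chart extending smoothly to a larger ball, and compute norms of tensors in it. The norm of $C^\omega$ is the sum, over charts and components $u$, of
\[
\sup|u|+\sup_{y\neq y'}\frac{|u(y)-u(y')|}{\omega(|y-y'|)}.
\]
The norm of $C^0\cap W^{1,q}$ is the sum of the two norms. The set $\MM_E(\Lambda,K)$ is an open subset of a complete metric space, so it is a Baire space, and $\Sm(\Lambda,K)$ is dense in it. If $g_k\to g$ uniformly and $g$ is positive definite, the identity map $(M,\dist_{g_k})\to(M,\dist_g)$ is bi-Lipschitz with constants tending to $1$.

\begin{rem}\label{rem:interp}
Let $u_k\to0$ in $C^0\cap W^{1,2}$, and assume that $u_k$ is bounded in $W^{1,p}$ for some $p\in(2,\infty]$. By H\"older's inequality, $u_k\to0$ in $W^{1,q}$ for $2\le q<p$. If $p=\infty$, then $u_k\to0$ also in $C^\omega$, for every non-Lipschitz modulus $\omega$. Indeed, the seminorm of $u_k$ is at most $\sup_{t>0}\min\{Ct,2\|u_k\|_\infty\}/\omega(t)$, which tends to zero.\fr
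\end{rem}

In a coordinate domain we write $\Gamma(\xi,\xi)$ for the vector with components $\Gamma^k_{ij}\xi^i\xi^j$, and we regard $1$-forms as $\RR^n$-valued functions. The inequality $\sym_g\alpha\ge-hI$ means that, for every constant vector $\xi\in\RR^n$,
\begin{equation}\label{eq:weak}
\xi\cdot\partial_\xi\alpha-\Gamma(\xi,\xi)\cdot\alpha\ge-h|\xi|^2\qquad\text{in the sense of distributions.}
\end{equation}
The inequality $\sym_g\alpha\ge-h\,g$ is understood in the same way, with $g(\xi,\xi)$ in place of $|\xi|^2$. It says that $\sym_g\alpha+h\,g$ is a non-negative matrix-valued measure, so it does not depend on the coordinates.

\begin{rem}\label{rem:stab}
Inequality \eqref{eq:weak} passes to the limit if $g_k\to g$ in $C^0\cap W^{1,2}$ with $g$ positive definite, $\alpha_k\to\alpha$ weakly$^*$ in $L^\infty$, and $h_k\to h$ weakly in $L^p$. This is because the Christoffel symbols converge strongly in $L^2$.\fr
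\end{rem}

\subsection{Semiconvex functions}
Shortest paths of a continuous metric need not be extendable, so the Lipschitz continuity of semiconvex functions requires an argument. Estimate \eqref{eq:chord} below is a weak form of the regularity of shortest paths proved in \cite{LY}.

\begin{lem}\label{lem:lip}
Let $g$ be a Riemannian metric of class $C^{0,1/2}$. Then every semiconvex function on an open subset of $(M,\dist_g)$ is locally Lipschitz.
\end{lem}
\begin{proof}
We work in a chart centred at the given point. We first show that, if $R$ is small, every constant speed shortest path $\gamma$ with endpoints in $B_{2R}$ satisfies
\begin{equation}\label{eq:chord}
|\gamma_t-\gamma_0-t(\gamma_1-\gamma_0)|\le\tfrac12\,t\,|\gamma_1-\gamma_0|\qquad\text{for every }t\in[0,1].
\end{equation}
Let $l=\dist_g(\gamma_0,\gamma_1)$, which is comparable to $|\gamma_1-\gamma_0|$. Let $\|\cdot\|$ be the Euclidean norm defined by the constant matrix $g(\gamma_0)$, and set $u_t=(\gamma_t-\gamma_0)/t$. On $\gamma([0,t])$, the distance $\dist_g$ agrees with that of $\|\cdot\|$ up to a factor $1+O((tl)^{1/2})$. Thus, for $\tau\in[t/2,t]$, the numbers $\|u_t\|$, $\|u_\tau\|$ and $\|tu_t-\tau u_\tau\|$ equal $l$, $l$ and $(t-\tau)l$ up to such factors. Expanding the square of the third one gives $\|u_t-u_\tau\|\le Cl(tl)^{1/4}$. Summing over dyadic values of $t$ we get $\|u_t-u_1\|\le Cl^{5/4}$ for all $t\in(0,1]$, and \eqref{eq:chord} follows.

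Take $R$ so small that $\overline B_{2R}$ lies in a neighbourhood $V$ as in Definition \ref{def:sc}, and let $y_0,y\in B_{R/4}$. Suppose that $y_j\ne y$ has been defined and $r_j=|y-y_j|\le R/2$. Let $\gamma$ be a shortest path satisfying \eqref{eq:sc} from $y_j$ to the point $y_j+R(y-y_j)/r_j\in B_{2R}$, and set $y_{j+1}=\gamma_{r_j/R}$. By \eqref{eq:chord} and \eqref{eq:sc},
\[
r_{j+1}\le\frac{r_j}2,\qquad f(y_{j+1})-f(y_j)\le\frac{r_j}R\Big(\operatorname*{osc}_{B_{2R}}f+C\lambda R^2\Big).
\]
The points $y_j$ reach $y$ or converge to it. Since $f$ is continuous, summing over $j$ gives $f(y)-f(y_0)\le L|y-y_0|$, with $L$ independent of $y$ and $y_0$.
\end{proof}

\begin{rem}\label{rem:hess}
Let $g$ be smooth, and let $f$ be Lipschitz on an open coordinate ball. Assume that any two points of the ball are joined by a shortest path along which \eqref{eq:sc} holds. Then $\Hess_gf\ge-\lambda g$ on the ball. Indeed, shortest paths between nearby points are unique, so for small $t$
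\[
f(\exp_y(t\xi))+f(\exp_y(-t\xi))-2f(y)\ge-\lambda t^2g_y(\xi,\xi).
\]
We have $\exp_y(\pm t\xi)=y\pm t\xi-\frac12t^2\Gamma_y(\xi,\xi)+O(t^3)$. Since $f$ is Lipschitz, $t^{-2}\big(f(\exp_y(\pm t\xi))-f(y\pm t\xi)\big)$ converges in $L^1_{\rm loc}$ to $-\frac12\Gamma(\xi,\xi)\cdot\mathrm df$. Dividing by $t^2$ and letting $t\to0$ in the sense of distributions gives the claim.\fr
\end{rem}

\section{Main results}\label{sec:main}

We first construct the perturbation in a fixed Euclidean ball. We then transplant it to $M$ and prove Theorems \ref{thm:main}, \ref{thm:dich} and \ref{thm:Lp}.

\subsection{Auxiliary results}
Let $2\le m\le n-1$, $a\ge1$ and $\beta\in(0,1)$. Let $P$ be the orthogonal projection of $\RR^n$ onto an $m$-dimensional subspace, and let $Q=I-P$. For $v$ in the range of $P$, set
\[
T=aP+Q,\qquad A_v=P-(2-\beta)\,v\otimes v.
\]
We say that the triple $(m,a,\beta)$ is \emph{admissible} for the gauge $\Lambda$ if
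\begin{equation}\label{eq:adm}
\Lambda(A_v\wedge T)>0\qquad\text{for every $v$ in the range of $P$ with }|v|\le1.
\end{equation}
By invariance, this does not depend on the subspace.

\begin{lem}\label{lem:adm}
The following hold.
\begin{enumerate}[label=\roman*)]
\item For every $\beta\in(0,1)$, the triple $(2,(n-1)/\beta,\beta)$ is admissible for $\Ric$.
\item Assume that some tensor $R$ with $\Lambda(R)\ge0$ has a negative sectional curvature. Then $(n-1,1,\beta)$ is admissible for $\Lambda$ if $\beta<1$ is close enough to $1$.
\end{enumerate}
\end{lem}
\begin{proof}
For i), we have $\tr T=2a+n-2$ and $A_vT=TA_v=aA_v$. Moreover $\tr A_v\ge\beta$ and $A_v\ge-P$. By \eqref{eq:ricKN}, the Ricci tensor of $A_v\wedge T$ is
\[
a(\tr A_v)P+(n-2)A_v+(\tr A_v)Q\ge\big(a\beta-(n-2)\big)P+\beta Q=P+\beta Q.
\]

For ii), after a rotation and a rescaling we may assume that $R_{1212}=-1$. Let $\bar R$ be the average of $R$ over the group of signed permutations of the coordinates that preserve the set $\{1,2\}$. By concavity and invariance, $\Lambda(\bar R)\ge0$. Invariance under sign changes forces $\bar R_{ijkl}=0$ unless $\{i,j\}=\{k,l\}$. Invariance under permutations then gives $\bar R=[-1,t_1,t_2]$ for some $t_1,t_2\in\RR$. For every $t$,
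\[
t\,[0,1,2]=\bar R+[1,1,1]+[0,\;t-1-t_1,\;2t-1-t_2],
\]
and the last term has non-negative curvature operator when $t$ is large. By superadditivity and \eqref{eq:Pi}, we conclude that $\Lambda(\Pi\wedge I)>0$ for every orthogonal projection $\Pi$ of rank $n-2$.

Now let $m=n-1$ and $a=1$, so that $T=I$. By continuity and compactness, it is enough to check \eqref{eq:adm} for $\beta=1$. Write $v=|v|e$, with $e$ a unit vector in the range of $P$, and let $\Pi=P-e\otimes e$. Then
\[
A_v\wedge I=\Pi\wedge I+(1-|v|^2)\,(e\otimes e)\wedge I.
\]
The last term has non-negative curvature operator, hence $\Lambda(A_v\wedge I)\ge\Lambda(\Pi\wedge I)>0$.
\end{proof}

For the rest of this subsection we fix a gauge $\Lambda$, an admissible triple $(m,a,\beta)$, and an exponent $p\in(m,\infty]$ such that
\begin{equation}\label{eq:betap}
\beta<1-\frac mp.
\end{equation}
Balls of $\RR^m$ are denoted by $D_r(x)$, and $D_r=D_r(0)$. We split $\RR^n=\RR^{n-m+1}\times\RR^{m-1}$ and define
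\[
Y(x,\theta)=\big((1+x_m)\,\theta,\;x_1,\dots,x_{m-1}\big),\qquad x\in D_{1/2},\quad\theta\in S^{n-m}.
\]
This is a diffeomorphism onto an open set $\mathcal T\subseteq B_{3/2}$. Through it, we regard functions of $x$ as functions on $\mathcal T$. For fixed $\theta$, the map $Y(\cdot,\theta)$ is an affine isometric embedding, and we call $J_\theta:\RR^m\to\RR^n$ its linear part. At the point $Y(x,\theta)$ we let $P$ be the orthogonal projection onto the range of $J_\theta$. Then $Q=I-P$ projects onto the tangent space of the round sphere $Y(x,S^{n-m})$, and $T=aP+Q$ is a smooth tensor field on $\overline{\mathcal T}$.

Since $m\ge2$, the unit vector $e_*=J_\theta e_1$ does not depend on $\theta$. For a bounded measurable $1$-form $\alpha$ on $B_2$ we set
\begin{equation}\label{eq:I}
\II(\alpha)=\fint_{D_{1/8}}\fint_{S^{n-m}}\alpha(Y(x,\theta))\cdot e_*\dd\theta\dd x.
\end{equation}
This is the integral of $\alpha\cdot e_*$ against a fixed bounded probability density. Hence $\II$ is continuous under $L^1$ convergence and under weak$^*$ convergence in $L^\infty$.

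\begin{prop}\label{prop:key}
There exist $\epsilon_0\in(0,1/4]$ and $C_0>0$, depending only on $n,\Lambda,m,a,\beta,p$, with the following property. Let $\epsilon\in(0,\epsilon_0]$, $K\in\RR$ and $\Theta>0$. Let $g$ be a smooth metric on $\overline B_2$ such that
\[
\Lambda(g)>K\qquad\text{and}\qquad|g-I|<\epsilon\qquad\text{on }\overline B_2.
\]
Then there are smooth metrics $g_\delta$, defined for all small $\delta>0$ and equal to $g$ outside a fixed compact subset of $\mathcal T$, such that:
\begin{enumerate}[label=\roman*)]
\item as $\delta\searrow0$, the metrics $g_\delta$ converge to $g$ in $C^0\cap W^{1,2}$ and stay bounded in $W^{1,p}$;
\item $\Lambda(g_\delta)>K$ on $\overline B_2$;
\item if $|\alpha|\le1$ and $\sym_{g_\delta}\alpha\ge-hI$ on $B_2$, where $h\ge0$ and $\|h\|_{L^p(B_2)}\le\Theta$, then $\II(\alpha)<C_0\epsilon$.
\end{enumerate}
\end{prop}

It is essential that $C_0$ depends neither on $\Theta$ nor on the derivatives of $g$.

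\begin{proof}
The construction has two further parameters, $\rho\in(0,1/16]$ and $L\ge1$, which are fixed in Step 4. Constants $c,C$ depend only on $n,\Lambda,m,a,\beta,p$. Constants $C'$ may also depend on $g,\epsilon,\Theta$, but not on $\rho,L,\delta$. All estimates are meant for $\delta$ small enough in terms of all the other data.
\smallskip

\emph{Step 1: the metrics.} Let $z_1,\dots,z_N$ be a maximal $\epsilon\rho$-separated subset of $D_{1/8}$. Then
\begin{equation}\label{eq:net}
D_{1/8}\subseteq\bigcup_{i=1}^ND_{\epsilon\rho}(z_i),\qquad N(\epsilon\rho)^m\le C.
\end{equation}
Set $x^i=z_i+\rho e_1$, so that $D_{2\rho}(x^i)\subseteq D_{5/16}$. For $x\in D_{1/2}$ define
\[
r_i(x)=\big(|x-x^i|^2+\delta^2\big)^{1/2},\qquad\eta=L\,\delta^{1-\beta-m/p},\qquad\psi=\eta\sum_{i=1}^Nr_i^\beta,\qquad w=\eta\sum_{i=1}^Nr_i^{\beta-2}.
\]
By \eqref{eq:betap}, $\eta\to0$ as $\delta\searrow0$. Fix $\chi\in C_c^\infty(D_{1/2})$ with $\chi=1$ on $D_{1/3}$, and let
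\[
g_\delta=g-2\chi\psi\,T.
\]
With $v_i=(x-x^i)/r_i$ we have $|v_i|\le1$ and
\begin{equation}\label{eq:derpsi}
\nabla\psi=\beta\eta\sum_ir_i^{\beta-1}v_i,\qquad\nabla^2\psi=\beta\eta\sum_ir_i^{\beta-2}\big(I_m-(2-\beta)\,v_i\otimes v_i\big).
\end{equation}
Since $r_i\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\psi\le N\eta,\qquad|\nabla\psi|^2\le\psi\,w\le N\eta\,w.
\end{equation}
We have $2(1-\beta)<m$, so $\|r_i^{\beta-1}\|_{L^2(D_{1/2})}\le C$. By \eqref{eq:betap}, $\|r_i^{\beta-1}\|_{L^p(D_{1/2})}\le C\delta^{\beta-1+m/p}$. Therefore $\|\nabla\psi\|_{L^2}\le CN\eta$ and $\|\nabla\psi\|_{L^p}\le CNL$, which proves i). In particular, we may assume from now on that $N\eta\le1$ and $|g_\delta-I|<\epsilon$.
\smallskip

\emph{Step 2: the curvature.} Let $\mathcal T'=Y(D_{1/3}\times S^{n-m})$. On $\mathcal T\setminus\mathcal T'$ we have $r_i\ge1/8$. Thus $g_\delta\to g$ in $C^2$ on $\overline B_2\setminus\mathcal T'$, and ii) holds there.

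Consider a point $Y(x,\theta)\in\mathcal T'$. As a function on $\mathcal T$, $\psi$ has Euclidean gradient $J_\theta\nabla\psi$, and its Euclidean Hessian differs from $J_\theta\nabla^2\psi\,J_\theta^{\mathsf T}$ by at most $C|\nabla\psi|$. Hence \eqref{eq:Rm} and \eqref{eq:derpsi} give, in Euclidean components,
\[
|\Rm(g_\delta)-\Rm(g)-S|\le C'\big(\psi+|\nabla\psi|+|\nabla\psi|^2\big),\qquad\text{where }S=\beta\eta\sum_ir_i^{\beta-2}A_{J_\theta v_i}\wedge T.
\]
Clearly $|S|\le Cw$. By \eqref{eq:adm}, compactness and superadditivity, $\Lambda(S)\ge cw$.

The columns of $g_\delta^{-1/2}$ form a $g_\delta$-orthonormal frame. This matrix differs from $g^{-1/2}$ by at most $C\psi$, and from $I$ by at most $C\epsilon$. We use the first bound to express $\Rm(g)$ in this frame, and the second to express $S$. Since $\Lambda$ is superadditive and Lipschitz, we obtain
\begin{align*}
\Lambda(g_\delta)&\ge\Lambda(g)+(c-C\epsilon)\,w-C'\big(\psi+|\nabla\psi|+|\nabla\psi|^2\big)\\
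&\ge\Lambda(g)+(c-C\epsilon)\,w-C'\sqrt{N\eta}\,(1+w),
\end{align*}
where the second line follows from \eqref{eq:CS}. Choose $\epsilon_0\le1/4$ with $C\epsilon_0\le c/2$. As $\min_{\overline B_2}\Lambda(g)>K$ and $N\eta\to0$, item ii) holds for small $\delta$.
\smallskip

\emph{Step 3: averaging over the spheres.} Let $\alpha$ and $h$ be as in iii), and let $\Gamma$ denote the Christoffel symbols of $g_\delta$. If $\zeta_\sigma$ is a standard mollifier, then $(\Gamma\cdot\alpha)*\zeta_\sigma-\Gamma\cdot(\alpha*\zeta_\sigma)\to0$ uniformly on $\mathcal T$ as $\sigma\searrow0$, because $\Gamma$ is continuous and $|\alpha|\le1$. Hence, mollifying \eqref{eq:weak}, it suffices to prove $\II(\alpha)\le C\epsilon$ when $\alpha$ and $h\ge0$ are smooth on $\mathcal T$, $|\alpha|\le1$, $\|h\|_{L^p(\mathcal T)}\le\Theta+1$, and \eqref{eq:weak} holds pointwise on $\mathcal T$.

On $\mathcal T'$ we have $|\partial_lg_\delta+2(\partial_l\psi)T|\le C'$ for every $l$. Recall that
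\[
\Gamma^k(\xi,\xi)=g_\delta^{kl}\Big((\partial_\xi g_\delta)(\xi,e_l)-\tfrac12(\partial_lg_\delta)(\xi,\xi)\Big).
\]
Therefore, for every unit vector $\xi$,
\begin{equation}\label{eq:G1}
|\Gamma(\xi,\xi)|\le C|\nabla\psi|+C'.
\end{equation}
If moreover $\xi$ is in the range of $Q$, then $\partial_\xi\psi=0$ and $T(\xi,\xi)=1$, so that
\begin{equation}\label{eq:G2}
|\Gamma(\xi,\xi)-J_\theta\nabla\psi|\le C\epsilon|\nabla\psi|+C'.
\end{equation}
For $x\in D_{1/3}$ define
\[
b(x)=\fint_{S^{n-m}}J_\theta^{\mathsf T}\alpha(Y(x,\theta))\dd\theta\in\RR^m,\qquad H(x)=\fint_{S^{n-m}}h(Y(x,\theta))\dd\theta.
\]
Then $|b|\le1$, $\|H\|_{L^p(D_{1/3})}\le C'$, and $\II(\alpha)=\fint_{D_{1/8}}b_1\dd x$.

We use \eqref{eq:weak} twice. First we take $\xi=J_\theta v$, with $v\in\RR^m$, and average in $\theta$. By \eqref{eq:G1},
\begin{equation}\label{eq:normal}
v\cdot\partial_vb\ge-G\,|v|^2\quad\text{on }D_{1/3},\qquad\text{where }G=H+C|\nabla\psi|+C'.
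\end{equation}
Next we sum \eqref{eq:weak} over an orthonormal basis $\xi_1,\dots,\xi_{n-m}$ of the range of $Q$, and average in $\theta$. The sum $\sum_j\xi_j\cdot\partial_{\xi_j}\alpha$ is the tangential divergence of $\alpha$ on a round sphere of radius $1+x_m\ge1/2$. By the divergence theorem on that sphere, its average has absolute value at most $2(n-m)$. Dividing by $n-m\ge1$ and using \eqref{eq:G2}, we get
\begin{equation}\label{eq:tangential}
\nabla\psi\cdot b\le H+C\epsilon|\nabla\psi|+C'\qquad\text{on }D_{1/3}.
\end{equation}
\smallskip

\emph{Step 4: the bound on $\II(\alpha)$.} Fix $i$ and let $v\in D_\epsilon(e_1)$, so that $|v|^2<2$. Set $\mu=\eta\delta^{\beta-1}=L\delta^{-m/p}\ge L$. By \eqref{eq:derpsi},
\[
\big|\nabla\psi(x^i+\delta v)-\beta\mu\,(1+|v|^2)^{\beta/2-1}\,v\big|\le N\eta\,(\epsilon\rho/2)^{\beta-1}\le1
\]
for small $\delta$, since the other centres are at distance at least $\epsilon\rho$ from $x^i$. The coefficient of $v$ lies between $\beta\mu/3$ and $\mu$. Dividing \eqref{eq:tangential} by it, we find
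\begin{equation}\label{eq:exit}
v\cdot b(x^i+\delta v)\le C\epsilon+\frac{C'}\mu\big(1+H(x^i+\delta v)\big).
\end{equation}
By \eqref{eq:normal}, the function $t\mapsto v\cdot b(x^i+tv)$ has derivative at least $-2G(x^i+tv)$. We integrate from $-\rho$ to $\delta<\rho$, and use \eqref{eq:exit} together with $|v-e_1|<\epsilon$. This gives
\begin{equation}\label{eq:point}
\big(b_1(x^i-\rho v)\big)^+\le C\epsilon+\frac{C'}\mu\big(1+H(x^i+\delta v)\big)+2\int_{-\rho}^\rho G(x^i+tv)\dd t,
\end{equation}
where we may take the positive part because the right-hand side is non-negative.

We now average \eqref{eq:point} over $v\in D_\epsilon(e_1)$. The point $x^i-\rho v$ ranges over $D_{\epsilon\rho}(z_i)$. By H\"older's inequality, the average of $H(x^i+\delta v)$ is at most $C'\delta^{-m/p}$. So the second term contributes at most $C'/L$. For the third term, the change of variables $x=x^i+tv$ and Fubini's theorem give
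\begin{align*}
\fint_{D_\epsilon(e_1)}\int_{-\rho}^\rho G(x^i+tv)\dd t\dd v&\le C'\int_0^\rho t^{-m}\int_{D_{2t}(x^i)}G\dd x\dd t\\
&\le C'\int_{D_{2\rho}(x^i)}\frac{G(x)}{|x-x^i|^{m-1}}\dd x.
\end{align*}
Since $p>m$, by H\"older's inequality the part $H+C'$ of $G$ contributes at most $C'\rho^{1-m/p}$. The part $C|\nabla\psi|$ contributes at most $C'N\eta$, because for every $j$
\[
|x-x^j|^{\beta-1}|x-x^i|^{1-m}\le|x-x^j|^{\beta-m}+|x-x^i|^{\beta-m},
\]
and the right-hand side has integral at most $C$ on $D_{1/2}$. Altogether,
\[
\fint_{D_{\epsilon\rho}(z_i)}b_1^+\dd x\le C\epsilon+C'\big(L^{-1}+\rho^{1-m/p}+N\eta\big).
\]
We fix $L$ large and $\rho$ small so that $C'(L^{-1}+\rho^{1-m/p})\le\epsilon$. This also fixes $N$, and then $C'N\eta\le\epsilon$ for all small $\delta$. None of these choices depends on $\alpha$ or $h$. Summing over $i$ and using \eqref{eq:net}, we conclude that $\II(\alpha)\le C\epsilon$. Item iii) follows with $C_0=C+1$.
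\end{proof}

To use Proposition \ref{prop:key} on $M$ we need a countable supply of coordinate balls. A \emph{rational chart} is a pair $(\varphi,s)$, where $s>0$ is rational and $\varphi:\overline B_5\to M$ is given, in one of the charts of the fixed atlas, by an invertible affine map with rational coefficients. A continuous metric $g$ is \emph{$\epsilon$-flat} in $(\varphi,s)$ if
\[
|s^{-2}\varphi^*g-I|<\epsilon\qquad\text{on }\overline B_5.
\]
This condition is open under uniform convergence of $g$. The next lemma says that the functional $\II$ detects every non-zero bounded $1$-form.

\begin{lem}\label{lem:blow}
Let $g$ be a continuous metric on $M$. Let $\alpha$ be a locally bounded measurable $1$-form on an open set $U$, not zero almost everywhere. Then there is $z\in U$ with the following property. For every neighbourhood $V\subseteq U$ of $z$ there exist a rational $\epsilon\in(0,\epsilon_0]$, a rational chart $(\varphi,s)$ with $\varphi(\overline B_5)\subseteq V$ in which $g$ is $\epsilon$-flat, and a constant $\kappa>0$ such that
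\[
|\kappa\,\varphi^*\alpha|\le1\quad\text{a.e.\ on }B_5,\qquad\II(\kappa\,\varphi^*\alpha)>C_0\epsilon.
\]
\end{lem}
\begin{proof}
We work in a chart of the atlas. Let $z$ be a Lebesgue point of $\alpha$ with $\alpha(z)\neq0$. Choose a matrix $F$ with $F^{\mathsf T}g(z)F=I$. After multiplying $F$ on the right by a rotation, we have $F^{\mathsf T}\alpha(z)=\tau e_*$ with $\tau>0$. Let $\ell$ be an essential upper bound for $|F^{\mathsf T}\alpha|$ near $z$. Fix a rational $\epsilon\in(0,\epsilon_0]$ with $C_0\epsilon<\tau/(2\ell)$.

For $s>0$ let $\varphi(y)=z+sFy$ and $\kappa=(2s\ell)^{-1}$. As $s\searrow0$, the metrics $s^{-2}\varphi^*g$ converge to $I$ uniformly on $\overline B_5$. The forms $\kappa\,\varphi^*\alpha$ are eventually bounded by $1/2$ and converge in $L^1(B_5)$ to the constant $\tau e_*/(2\ell)$. Hence all the required inequalities hold strictly for some small rational $s$. For this $s$, the form $\varphi^*\alpha$ depends continuously on $(z,F)$ in $L^1(B_5)$. So the inequalities persist when $z$ and $F$ are replaced by close enough rational approximations.
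\end{proof}

\subsection{Proof of the main results}
We start from the general dichotomy, of which Theorem \ref{thm:main} is a special case.

\begin{proof}[Proof of Theorem \ref{thm:dich}]
For item i), let $t\ge0$ be such that $K+t\Lambda([1,1,1])\ge0$. If $\Lambda(R)\ge K$, then $\Lambda(R+t[1,1,1])\ge0$, so all sectional curvatures of $R$ are at least $-t$. Hence $(M,\dist_g)$ is a Gromov--Hausdorff limit of manifolds with sectional curvature at least $-t$. It is therefore an Alexandrov space, and squared distance functions on it are semiconcave, see \cite{BGP,Pet}.

We turn to item ii). Write $\MM=\MM_{C^\omega}(\Lambda,K)$. Take $p=\infty$ and the admissible triple given by item ii) of Lemma \ref{lem:adm}. Then \eqref{eq:betap} holds, and we let $\epsilon_0,C_0$ be given by Proposition \ref{prop:key}.

Let $(\varphi,s)$ be a rational chart, let $\epsilon\in(0,\epsilon_0]$ be rational, and let $\lambda\ge1$ be an integer. Let $\mathcal O\subseteq\MM$ be the open set of metrics that are $\epsilon$-flat in $(\varphi,s)$. Let $\mathcal Z=\mathcal Z(\varphi,s,\epsilon,\lambda)$ be the set of those $g\in\mathcal O$ for which there is $f:\varphi(\overline B_5)\to\RR$ such that:
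\begin{enumerate}[label=(\alph*)]
\item $f\circ\varphi$ is $1$-Lipschitz for the Euclidean distance, and $\II(\mathrm d(f\circ\varphi))\ge C_0\epsilon$;
\item any two points of $\varphi(\overline B_2)$ are joined by a shortest path of $(M,\dist_g)$ that lies in $\varphi(\overline B_5)$ and satisfies \eqref{eq:sc}.
\end{enumerate}
We claim that $\mathcal Z$ is nowhere dense in $\MM$. It suffices to show that it is relatively closed in $\mathcal O$ and has empty interior.

Let $g_k\in\mathcal Z$ converge to $g\in\mathcal O$, and let $f_k$ be corresponding functions, normalized by $f_k(\varphi(0))=0$. Along a subsequence, $f_k\to f$ uniformly and $\mathrm d(f_k\circ\varphi)\to\mathrm d(f\circ\varphi)$ weakly$^*$. So $f$ satisfies (a). Given two points of $\varphi(\overline B_2)$, the paths provided by (b) for $g_k$ are equi-Lipschitz. As $\dist_{g_k}\to\dist_g$ uniformly, they subconverge to a shortest path of $\dist_g$ along which $f$ satisfies \eqref{eq:sc}. Thus $g\in\mathcal Z$.

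Suppose now that $\mathcal Z$ contains a non-empty open set $\mathcal W\subseteq\MM$. Pick a smooth metric $g\in\mathcal W\cap\Sm(\Lambda,K)$. Apply Proposition \ref{prop:key} to $s^{-2}\varphi^*g$, with $s^2K$ in place of $K$ and with $\Theta=2\lambda s^2$. Let $\tilde g_\delta$ be the smooth metric on $M$ that equals $g$ outside $\varphi(B_2)$ and satisfies $\varphi^*\tilde g_\delta=s^2g_\delta$ on $B_2$. By item ii) of the proposition, $\tilde g_\delta\in\Sm(\Lambda,K)$. By item i) and Remark \ref{rem:interp}, $\tilde g_\delta\to g$ in $C^\omega$. So $\tilde g_\delta\in\mathcal W\subseteq\mathcal Z$ for small $\delta$, and there is a function $f$ satisfying (a) and (b) for $\tilde g_\delta$. A constant factor does not change the Christoffel symbols, so Remark \ref{rem:hess} gives
\[
\Hess_{g_\delta}(f\circ\varphi)\ge-\lambda s^2g_\delta\ge-\Theta I\qquad\text{on }B_2.
\]
Item iii) of the proposition yields $\II(\mathrm d(f\circ\varphi))<C_0\epsilon$, which contradicts (a). The claim is proved.

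There are countably many sets $\mathcal Z$. Let $g\in\MM$ lie outside all of them, and suppose that $f$ is a non-constant semiconvex function on a connected open set $U$. Since $\omega(t)\le\sqrt t$, Lemma \ref{lem:lip} shows that $f$ is locally Lipschitz. Hence $\alpha=\mathrm df$ is locally bounded and is not zero almost everywhere. Let $z$ be given by Lemma \ref{lem:blow}, let $V$ be a neighbourhood of $z$ as in Definition \ref{def:sc}, and let $\epsilon$, $(\varphi,s)$, $\kappa$ be given by the lemma for this $V$. Then $g$ is $\epsilon$-flat in $(\varphi,s)$ and $\kappa f$ satisfies (a).

As $\epsilon\le1/4$, two points of $\varphi(\overline B_2)$ are at distance at most $4s\sqrt{5/4}$. A path between them that leaves $\varphi(\overline B_5)$ has length at least $6s\sqrt{3/4}$, which is larger. So shortest paths between such points stay in $\varphi(\overline B_5)$, and $\kappa f$ satisfies (b) for a large enough integer $\lambda$. This means that $g\in\mathcal Z(\varphi,s,\epsilon,\lambda)$, a contradiction.
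\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The tensor $[-1,1,1]$ has a negative sectional curvature. The eigenvalues of its Ricci tensor are $n-3$ and $n-1$, which are non-negative as $n\ge3$. Hence item ii) of Theorem \ref{thm:dich} applies to the gauge $\Ric$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
Write $\MM=\MM_{C^0\cap W^{1,q}}(\Ric,K)$. The spaces $L^p_{\rm loc}$ decrease as $p$ increases, so it is enough to treat each rational $p>q$ separately. Fix such a $p$, and let $m=2$, $\beta=\frac12(1-\frac2p)$ and $a=(n-1)/\beta$. By item i) of Lemma \ref{lem:adm} this triple is admissible, and \eqref{eq:betap} holds. Let $\epsilon_0,C_0$ be given by Proposition \ref{prop:key}.

Let $(\varphi,s)$ be a rational chart, let $\epsilon\in(0,\epsilon_0]$ be rational, and let $\Theta\ge1$ be an integer. Let $\mathcal O\subseteq\MM$ be the open set of metrics that are $\epsilon$-flat in $(\varphi,s)$. This time, let $\mathcal Z$ be the set of those $g\in\mathcal O$ for which there are a $1$-form $\alpha$ and a function $h\ge0$ on $B_2$ with
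\[
|\alpha|\le1,\qquad\|h\|_{L^p(B_2)}\le\Theta,\qquad\sym_{\varphi^*g}\alpha\ge-hI,\qquad\II(\alpha)\ge C_0\epsilon.
\]
By weak compactness and Remark \ref{rem:stab}, $\mathcal Z$ is relatively closed in $\mathcal O$. Given a smooth $g\in\mathcal O\cap\Sm(\Ric,K)$, construct $\tilde g_\delta\in\Sm(\Ric,K)$ from Proposition \ref{prop:key} as in the proof of Theorem \ref{thm:dich}, using the present $p$ and $\Theta$. By item i) of the proposition and Remark \ref{rem:interp}, $\tilde g_\delta\to g$ in $C^0\cap W^{1,q}$. By item iii), $\tilde g_\delta\notin\mathcal Z$. Hence $\mathcal Z$ has empty interior, and it is nowhere dense.

Let $g$ lie outside these countably many sets. Let $\alpha$ and $h$ be as in the statement, with $h\in L^p_{\rm loc}(U)$, and suppose that $\alpha$ is not zero almost everywhere. Lemma \ref{lem:blow}, applied with $V=U$, provides $\epsilon$, $(\varphi,s)$ and $\kappa$. Since $\varphi^*g\le2s^2I$, we have
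\[
\sym_{\varphi^*g}(\kappa\,\varphi^*\alpha)\ge-2\kappa s^2\,(|h|\circ\varphi)\,I\qquad\text{on }B_2,
\]
and $|h|\circ\varphi\in L^p(B_2)$. So $g$ belongs to the corresponding set $\mathcal Z$ when $\Theta$ is large enough, a contradiction.
\end{proof}

\begin{rem}\label{rem:smooth}
Let $g$ satisfy the conclusion of Theorem \ref{thm:Lp} with $q=2$, and let $g_k\in\Sm(\Ric,K)$ converge to $g$ in $C^0\cap W^{1,2}$. The smooth manifolds $(M,g_k)$ have Ricci curvature larger than $K$ and are uniformly bi-Lipschitz to each other. Let $f_k$ be smooth functions on $M$ with uniformly bounded gradients, and assume that the negative parts of $\Hess_{g_k}f_k$ are bounded in $L^p$ for some $p>2$. Then $\operatorname{osc}_Mf_k\to0$. Indeed, after subtracting constants the functions $f_k$ subconverge uniformly, and every limit is constant by Remark \ref{rem:stab} and Theorem \ref{thm:Lp}.\fr
\end{rem}

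\end{document}
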